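\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bT}{\mathbf T}
\newcommand{\sT}{\underline{\mathbf T}}
\newcommand{\bP}{\mathbf P}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\tP}{\widetilde P}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Spectrum and endotrivial objects]{On the Spectrum and the Endotrivial Objects of\\ a Finite Tensor Category}
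\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 18M05, 18G65; Secondary 16T05, 14C22}
\keywords{finite tensor categories, tensor triangular geometry, endotrivial modules}

\begin{abstract}
The invertible objects in the stable category of a finite tensor category $\bT$ form a group, which generalizes the group of endotrivial modules of a finite group. Nakano, Vashaw and Yakimov asked whether it is finitely generated for every finite dimensional Hopf algebra. They also conjectured that the Balmer spectrum of the stable category is computed by cohomology.

We prove that their conjecture implies a positive answer to their question for all quasitriangular and all unipotent Hopf algebras. More generally, whenever cohomological support detects membership in thick ideals of $\bT\boxtimes\bT\boxtimes\bT$, the invertible objects that commute with the simple objects of $\bT$ form a finitely generated group. The proof uses no subalgebras or rank varieties. It is a N\'eron--Severi theorem for periodic complexes on the support variety.

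The result is unconditional for several families, including Drinfeld doubles of Frobenius kernels of groups with a quasi-logarithm and unipotent finite supergroup schemes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{\ }
Endotrivial modules were introduced by Dade \cite{Da}. They are the invertible objects in the stable module category of a finite group. Puig \cite{Pu} proved that they form a finitely generated group, and Carlson and Th\'evenaz \cite{CT} classified them for $p$-groups. These results depend on restriction to a finite list of subgroups over which the answer is known.

Carlson and Nakano conjectured that finite generation persists for finite group schemes \cite[Section 10]{CN1}. They proved that there are only finitely many endotrivial modules of each dimension \cite{CN2}. Balmer \cite{Bal}, building on \cite{BBC}, related endotrivial modules to line bundles on the support variety. This suggests that finite generation should be a counterpart of the N\'eron--Severi theorem.

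\subsection{\ }
Let $\bT$ be a finite tensor category over an algebraically closed field $k$, with stable category $\sT$. Denote by $\Pic(\sT)$ the group of invertible objects of $\sT$. It is called the \emph{group of endotrivial objects} in \cite[Section 4.1]{NVY2}, where the following problem is posed for the module categories of finite dimensional Hopf algebras.

\medskip\noindent
\textbf{Problem A.} \emph{Is the group $\Pic(\sT)$ finitely generated?}
\medskip

A general Hopf algebra has no known supply of small subalgebras, and no known rank variety. We replace these tools by the thick ideals of the Deligne product $\bT^{\boxtimes3}$.

The categorical center $C^\bullet$ of the cohomology ring $R^\bullet$ is defined in \cite{NVY2} by commutation with the simple objects. The analogous subgroup is
\[
\Pic_c(\sT):=\{L\in\Pic(\sT): L\otimes S\cong S\otimes L\text{ in }\sT\text{ for all simple }S\in\bT\}.
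\]
It is all of $\Pic(\sT)$ if $\bT$ is braided, or if $\bT$ is \emph{unipotent}, meaning that $\unit$ is its only simple object.

\subsection{\ }
Write $W(M)\subseteq\Proj R^\bullet$ for the cohomological support of $M$, and $\langle M\rangle$ for the two-sided thick ideal of $\sT$ generated by $M$. Consider two conditions on $\bT$:
\begin{itemize}
\item[(fg)] $R^\bullet$ is noetherian, and $\Ext^\bullet(M,N)$ is a finitely generated $R^\bullet$-module for all $M,N$;
\item[(cl)] (fg) holds, and $W(M)\subseteq W(N)$ implies $M\in\langle N\rangle$.
\end{itemize}
Etingof and Ostrik conjectured that (fg) always holds \cite{EO}. Our main result is the following.

\medskip\noindent
\textbf{Theorem B.} \emph{Let $\bT$ be a finite tensor category such that $\bT^{\boxtimes3}$ satisfies} (cl)\emph{.}
\begin{enumerate}
\item[(a)] \emph{The group $\Pic_c(\sT)$ is finitely generated. Its torsion elements form a finite normal subgroup with free abelian quotient.}
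\item[(b)] \emph{There are a projective scheme $X$, finite and surjective over $\Proj R^\bullet$, and homomorphisms $\deg_\gamma:\Pic_c(\sT)\to\mathbb R$ indexed by the curves $\gamma$ in $X$, whose common kernel is the torsion subgroup.}
\item[(c)] \emph{The rank of $\Pic_c(\sT)$ is at most the Picard number of any smooth projective scheme that surjects onto $X$.}
\end{enumerate}

\subsection{\ }
Part (a) of \cite[Conjecture E]{NVY2} states that the comparison map $\rho:\Spc\sT\to\Proj C^\bullet$ is a homeomorphism for every finite tensor category. We call this the \emph{spectrum conjecture}. Solberg, Vashaw and Witherspoon \cite{SVW} have derived consequences of it for bimodules over unipotent Hopf algebras. We show that it also governs Problem A, with no separate finiteness assumption on cohomology.

\medskip\noindent
\textbf{Theorem C.}
\begin{enumerate}
\item[(a)] \emph{If the spectrum conjecture holds for $\bT$, then $\bT$ satisfies} (fg) \emph{and} (cl)\emph{. In particular, the spectrum conjecture implies the Etingof--Ostrik conjecture.}
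\item[(b)] \emph{If it holds for $\bT^{\boxtimes3}$, then $\Pic_c(\sT)$ is finitely generated. In particular, the spectrum conjecture implies a positive answer to Problem A for all quasitriangular and all unipotent Hopf algebras.}
\end{enumerate}
\medskip

Published classifications of thick ideals verify the hypothesis of Theorem B in several cases.

\medskip\noindent
\textbf{Corollary D.} \emph{Let $k$ have characteristic $p>0$. The group of endotrivial modules is finitely generated for}
\begin{enumerate}
\item[(a)] \emph{the Drinfeld double of any Frobenius kernel of a smooth algebraic group with a quasi-logarithm;}
\item[(b)] \emph{any unipotent finite supergroup scheme, for $p$ odd;}
\item[(c)] \emph{any finite group scheme.}
\end{enumerate}

\subsection{\ }
To each endotrivial object $L$ we attach a periodic complex $V_L$ of vector bundles on a projective space, supported on $X$. Complexes of this kind are familiar from complete intersections \cite{BW}. The assignment $L\mapsto V_L$ is not monoidal. However, a reduction to the diagonal in $\bT^{\boxtimes3}$ shows that it is monoidal up to a bounded error: the complexes $V_{L_1}\otimes V_{L_2}\otimes V_{L_3}$ with $L_1L_2L_3=\unit$ lie in a bounded family. The principle that membership in a thick ideal gives a bound on size is modelled on Carlson's work for finite groups \cite{Ca}.

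The rest of the proof is algebraic geometry. We define the degree of $L$ on a curve, show that it is given by a numerical class, and show that bounded degrees force bounded length. The model for the last step is the boundedness of numerically trivial line bundles \cite{Kl}, and its main input is a theorem of Langer \cite{La}. The argument of \cite{CN2} then shows that bounded length leaves only finitely many objects.

\subsection{Executive Summary}
The spectrum conjecture is not proved here. Theorems B and C are implications, valid in every characteristic, and Corollary D is unconditional. If $\bT$ is neither braided nor unipotent, our results concern only the subgroup $\Pic_c(\sT)$, and Problem A for the whole group remains open.

\section{Background on supports and endotrivial objects}

\subsection{Conventions}
We refer to \cite{EGNO} for tensor categories. We assume that $\bT$ is not semisimple, since otherwise $\sT=0$. Projective and injective objects coincide, and $\sT$ is the quotient of $D^b(\bT)$ by the perfect complexes. Let $G$ be the direct sum of the simple objects. Write $\sHom^i(M,N)=\Hom_{\sT}(M,N[i])$.

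The ring $R^\bullet=\Ext^\bullet(\unit,\unit)$ acts on extension groups through $g\mapsto g\otimes\id$. Under (fg) the following facts are standard \cite{BPW}. The set $W(M)$ is the support of $\Ext^\bullet(G,M)$ and of $\Ext^\bullet(M,G)$. It contains the support of every $\Ext^\bullet(M,N)$, and it is empty exactly when $M=0$ in $\sT$. Moreover,
\[
W(M\otimes N)\subseteq W(M),\qquad W(\cone(g)\otimes M)=Z(g)\cap W(M),
\]
where $Z(g)$ is the zero locus of $g$. In particular, $W(L)=\Proj R^\bullet$ for invertible $L$. We always represent an element of $\Pic(\sT)$ by an object without projective summands.

\subsection{Objects of bounded size}
The next lemma adapts \cite[Section 2]{CN2}.

\begin{lemma}\label{northcott}
For each $b$, only finitely many $L\in\Pic(\sT)$ satisfy $\dim\sHom^0(G,L)\le b$.
\end{lemma}

\begin{proof}
A nonzero map from a simple object to $L$ cannot factor through an injective object, because $L$ has no injective summand. So the socle of $L$ has length at most $b$. Since $L$ embeds in the injective hull of its socle, its length is bounded.

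Identify $\bT$ with the modules over a finite dimensional algebra, and consider the variety of modules with the same composition factors as $L$. Choose $L'$ with $L\otimes L'\cong\unit\oplus Q$, where $Q$ is projective. The functor $-\otimes L'$ is exact, so it takes flat families of modules to flat families. Hence the set of $M$ for which $Q$ embeds in $M\otimes L'$ is open, and it contains $L$.

For such $M$, the object $Q$ splits off, and its complement has the single composition factor $\unit$. So $M\cong L$ in $\sT$. Comparing lengths gives $M\cong L$ in $\bT$. Thus the orbit of $L$ is open, and a variety has only finitely many open orbits.
\end{proof}

\subsection{Consequences of the spectrum conjecture}
The Balmer support is $V(M)=\{\bP\in\Spc\sT:M\notin\bP\}$. A homogeneous $g\in C^\bullet$ lies in $\rho(\bP)$ if and only if $\cone(g)\notin\bP$. Let $W_C(M)\subseteq\Proj C^\bullet$ be the central cohomological support.

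\begin{proposition}\label{conj}
If $\rho$ takes values in $\Proj C^\bullet$, then $\bT$ satisfies \emph{(fg)} and $R^\bullet$ is finite over $C^\bullet$. If $\rho$ is a homeomorphism onto $\Proj C^\bullet$, then $\bT$ satisfies \emph{(cl)}.
\end{proposition}

\begin{proof}
Consider tensor products of cones of homogeneous elements of $C^{>0}$. If all were nonzero, some prime would contain none of them, by \cite[Theorem 2.1.1]{NVY2}. Its image under $\rho$ would be the irrelevant ideal. So there are $g_1,\dots,g_s\in C^{>0}$ such that the complexes
\[
K_j=\cone(g_j)\otimes\dots\otimes\cone(g_1)\otimes G
\]
end with a perfect complex $K_s$. Then $\Ext^\bullet(G,K_s)$ is finite dimensional. The quotient of $\Ext^\bullet(G,K_{j-1})$ by $g_j$ embeds, up to a shift, in $\Ext^\bullet(G,K_j)$. Descending induction and the graded Nakayama lemma show that $\Ext^\bullet(G,G)$ is finite over the noetherian algebra generated by the $g_j$. This proves the first assertion.

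Now let $\rho$ be a homeomorphism. Given $M$, write $V(M)=\rho^{-1}Z(g_1,\dots,g_s)$ with $g_j\in C^\bullet$, and put $K=\bigotimes_j\cone(g_j)$. Each $\cone(g_j)$ commutes with the simple objects, which generate $\sT$. Hence a prime containing $\cone(g_j)\otimes N$ contains $\cone(g_j)$ or $N$. Therefore $V(K)=V(M)$.

Every thick ideal is an intersection of primes \cite[Proposition 4.1.1]{NVY1}, so $\langle K\rangle=\langle M\rangle$. By \cite[Corollary 6.1.2 and Proposition 7.1.1]{NVY2},
\[
W_C(M)=W_C(K)=Z(g_1,\dots,g_s).
\]
Thus $V(M)=\rho^{-1}W_C(M)$. Finally, $W_C(M)$ is the image of $W(M)$. So $W(M)\subseteq W(N)$ gives $V(M)\subseteq V(N)$, and hence $M\in\langle N\rangle$.
\end{proof}

This proves Theorem C(a). Theorem C(b) will follow from it and Theorem B.

\section{From endotrivial objects to periodic complexes}

\subsection{Periodic complexes}
Let $\tP=k[y_1,\dots,y_n]$ with $\deg y_i=2$, and let $\PP=\PP^{n-1}$ have the $y_i$ as homogeneous coordinates. A dg $\tP$-module $N$ defines a complex $\widetilde N$ of sheaves on $\PP$. Its term in degree $i$ is associated with the graded module $\bigoplus_tN^{i+2t}$. Thus $\widetilde N[2]=\widetilde N(1)$.

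We call $\widetilde N$ a \emph{periodic complex} when $N$ is semifree of finite rank. Every dg module with finitely generated cohomology is quasi-isomorphic to such an $N$. Tensor products of periodic complexes are formed over $\tP$. Locally, a periodic complex is a $\mathbb Z/2$-graded complex of finite free modules.

For a periodic complex $V$, or a pullback of one, put $\cH(V)=\cH^0(V)\oplus\cH^1(V)$. Write $h^i(V)$ for the dimension of the $i$th hypercohomology group. The support of $\cH(V)$ is the set of points at which the fibre of $V$ is not acyclic.

\begin{lemma}\label{model}
Let $V$ be a periodic complex with $h^i(V)\le b$ for $0\le i\le n$. Then there is a semifree module $E$ with at most $2^n(n+1)b$ generators, in degrees $0,\dots,n$, such that $V\cong\widetilde E$ in the derived category. The two are locally homotopy equivalent as $\mathbb Z/2$-graded complexes.
\end{lemma}

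\begin{proof}
Write $V=\widetilde N$, and let $N_+$ be the \v Cech complex of $N$ for the standard cover of $\PP$. Then $H^i(N_+)=H^i(\PP,V)$ and $k\otimes^{\mathbf L}_{\tP}N_+=0$. Let $N'\subseteq N_+$ consist of all positive degrees, together with a complement to the boundaries in degree zero. This is a dg submodule. It has the cohomology of $N_+$ in degrees $\ge0$, and $N_+/N'$ has cohomology only in negative degrees.

Compute $k\otimes^{\mathbf L}_{\tP}-$ by the Koszul complex, whose generators have degree one. For $N'$ the cohomology lies in degrees $\ge0$. By comparison with $N_+/N'$, it also lies in degrees $\le n$. Its dimension is therefore at most $2^n(n+1)b$. Let $E$ be a minimal semifree resolution of $N'$. The maps
\[
E\longrightarrow N'\longrightarrow N_+\longleftarrow N
\]
become quasi-isomorphisms after inverting any $y_i$. Quasi-isomorphic semifree modules are homotopy equivalent, which gives the last assertion.
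\end{proof}

\subsection{Tate cohomology as hypercohomology}
Fix positive integers $e_1,\dots,e_n$, and let $P=k[x_1,\dots,x_n]\subseteq\tP$ with $x_i=y_i^{e_i}$. Then $\tP$ is free over $P$ on a finite set $\mathcal B$ of monomials.

Let $\bT$ satisfy (fg). Let $F$ be a bounded above complex of projective objects with bounded cohomology, equipped with commuting chain maps $x_i:F\to F[2e_i]$. Suppose that $\Ext^\bullet(F,M)$ is finitely generated over $P$ for all $M$. Let $V(F,M)$ be the periodic complex obtained from a semifree model of $\tP\otimes_P\Hom(F,M)$.

\begin{lemma}\label{tate}
For all $i\in\mathbb Z$ we have $H^i(\PP,V(F,M))\cong\bigoplus_{b\in\mathcal B}\sHom^{i-\deg b}(F,M)$.
\end{lemma}

\begin{proof}
Let $\Theta^i(M)$ be the cohomology of the \v Cech complex of $\Hom(F,M)$ with respect to $x_1,\dots,x_n$. It suffices to show that $\Theta^i(M)\cong\sHom^i(F,M)$.

If $M$ is projective, then $\Ext^\bullet(F,M)$ is finite dimensional, so $\Theta^\bullet(M)=0$. Hence $\Theta^\bullet$ is a cohomological functor on $\sT$. The natural map $\Ext^i(F,M)\to\Theta^i(M)$ is bijective for $i\gg0$, because the local cohomology of a finitely generated graded module vanishes in large degrees. Dimension shifting produces a morphism of cohomological functors $\eta:\sHom^\bullet(F,-)\to\Theta^\bullet$. On each object it is bijective in large degrees.

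Let $g\in R^\bullet$ have degree $d\ge2$, and suppose that $\eta$ is bijective on $\cone(g)\otimes M$ in all degrees. Apply the five lemma to the triangle
\[
M\longrightarrow M[d]\longrightarrow\cone(g)\otimes M.
\]
Descending induction on the degree shows that $\eta$ is bijective on $M$. By (fg), a finite tensor product of such cones vanishes in $\sT$. The lemma follows by induction on the number of factors.
\end{proof}

\subsection{Reduction to the diagonal}
Assume that $\bT^{\boxtimes3}$ satisfies (cl). The K\"unneth formula shows that $\bT$ satisfies (fg). Choose generators $r_1,\dots,r_n$ of the even part of $R^\bullet$, of degrees $2e_1,\dots,2e_n$. Represent them by chain maps on a projective resolution $Q$ of $\unit$.

Put $F=Q^{\otimes n}\otimes G$, and let $x_i$ act by $r_i$ on the $i$th factor. These operators commute. The complex $F$ resolves $G$, and $x_i$ acts on $\Ext^\bullet(F,M)=\Ext^\bullet(G,M)$ as $r_i$ does. Let $X\subseteq\PP$ be the zero set of the kernel of $P\to R^\bullet$. It is finite and surjective over $\Proj R^\bullet$. For $L\in\Gamma:=\Pic_c(\sT)$, define
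\[
V_L:=V(F,L).
\]

\begin{proposition}\label{axioms}
The complexes $V_L$, for $L\in\Gamma$, have the following properties.
\begin{enumerate}
\item[(V1)] Each has support $X$. There are finitely many forms with common zero set $X$ that act null-homotopically on every $V_L$.
\item[(V2)] For each $i$, the number $h^i(V_{L_1}\otimes V_{L_2}\otimes V_{L_3})$ is bounded over all triples with $L_1L_2L_3=\unit$.
\item[(V3)] For each $b$, only finitely many $L$ satisfy $h^0(V_L)\le b$.
\end{enumerate}
\end{proposition}

\begin{proof}
The support is $X$ because $W(L)=\Proj R^\bullet$. An element $g$ of the kernel of $P\to R^\bullet$ acts by zero on the cohomology of the dg module defining $V_L$. Since $\tP$ has global dimension $n$, the element $g^{n+1}$ acts null-homotopically. This proves (V1). Property (V3) follows from Lemmas \ref{northcott} and \ref{tate}.

For (V2), let $x_i^{(t)}$ be the operator $x_i$ on the $t$th factor of $F^{\boxtimes3}$. Let $D$ be the Koszul complex on $F^{\boxtimes3}$ of the $2n$ commuting operators $x_i^{(t)}-x_i^{(t+1)}$, where $t=1,2$. Let $P$ act on $D$ through the first factor. Normalize the shift so that, for $M=L_1\boxtimes L_2\boxtimes L_3$,
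\[
\Hom(D,M)\simeq\Hom(F,L_1)\otimes_P^{\mathbf L}\Hom(F,L_2)\otimes_P^{\mathbf L}\Hom(F,L_3).
\]
Then $V(D,M)\simeq V_{L_1}\otimes V_{L_2}\otimes V_{L_3}$. For every $N\in\bT^{\boxtimes3}$, the module $\Ext^\bullet(D,N)$ is finite over $P^{\otimes3}$ and is killed by the differences. So it is finite over $P$, and Lemma \ref{tate} applies.

Let $\mathcal J$ consist of the objects $B$ in the stable category of $\bT^{\boxtimes3}$ such that, for each $i$, the number
\[
\dim\sHom^i(B,L_1\boxtimes L_2\boxtimes L_3)
\]
is bounded over all triples with $L_1L_2L_3=\unit$. This is a thick subcategory. We must show that $D\in\mathcal J$.

Let $m:\bT^{\boxtimes3}\to\bT$ be the exact functor with $m(M_1\boxtimes M_2\boxtimes M_3)=M_1\otimes M_2\otimes M_3$. It preserves projectives, and hence injectives. So its left adjoint is exact and preserves projectives. If $A$ is the image of $\unit$ under this left adjoint, then
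\begin{equation}\label{adj}
\Ext^\bullet(A,N)\cong\Ext^\bullet(\unit,mN),\qquad\sHom^\bullet(A,N)\cong\sHom^\bullet(\unit,mN).
\end{equation}

We first show that $\langle A\rangle\subseteq\mathcal J$. As a thick subcategory, $\langle A\rangle$ is generated by the objects $B'\otimes A\otimes B''$ with $B'$ and $B''$ simple. By rigidity and \eqref{adj}, the space $\sHom^i(B'\otimes A\otimes B'',L_1\boxtimes L_2\boxtimes L_3)$ has the form
\[
\sHom^i(\unit,\ S_1\otimes L_1\otimes S_1'\otimes S_2\otimes L_2\otimes S_2'\otimes S_3\otimes L_3\otimes S_3'),
\]
where the $S_t$ and $S_t'$ are simple and depend only on $B'$ and $B''$. The $L_t$ commute with simple objects and have product $\unit$. So this space does not depend on the triple.

It remains to show that $D\in\langle A\rangle$. Let $\Delta\subseteq\Proj(R^\bullet)^{\otimes3}$ be the diagonal, defined by the kernel of the multiplication map. By \eqref{adj}, the module $\Ext^\bullet(A,\unit)$ is $R^\bullet$ with the action through multiplication. Hence $\Delta\subseteq W(A)$.

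On the other hand, the Koszul filtration on $\Hom(D,N)$ is finite and natural in $N$. On the cohomology of its subquotients, $x_i^{(t)}$ agrees with the natural action of the class $r_i^{(t)}$. So $r_i^{(t)}-r_i^{(t+1)}$ acts nilpotently on $\Ext^\bullet(D,N)$. These differences define $\Delta$ as a set: odd classes are nilpotent unless the characteristic is two, and in that case their differences square to differences of even classes. Therefore $W(D)\subseteq\Delta\subseteq W(A)$, and (cl) gives $D\in\langle A\rangle$.
\end{proof}

\section{A boundedness theorem for periodic complexes}

In this section and the next, $\Gamma$ is any group and the $V_L$, for $L\in\Gamma$, are periodic complexes satisfying (V1)--(V3). Constants are independent of $L$ unless stated otherwise. By (V2) and Lemma \ref{model}, each triple product in (V2) has a model $\widetilde E$ with boundedly many generators, in degrees $0,\dots,n$. We call these the \emph{standard models}. They belong to a family of finite type.

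A family of coherent sheaves is \emph{bounded} if its members occur among the fibres of one coherent sheaf over a base of finite type. Generic flatness and noetherian induction show that kernels, cokernels, sheaves of homomorphisms and higher direct images preserve boundedness.

\subsection{Slopes on curves}
A \emph{curve in $X$} is a morphism $\gamma:C\to X$, where $C$ is a smooth connected projective curve over $k$ or over an algebraically closed extension of $k$. Put
\[
d(\gamma)=\deg\gamma^*\cO(1),\qquad U_\gamma(L)=\cH(\gamma^*V_L)/\text{torsion}.
\]
The bundle $U_\gamma(L)$ is nonzero by (V1). Let $\mu_\gamma(L)$ be its slope. Composing $\gamma$ with a finite cover multiplies both $d$ and $\mu$ by the degree of the cover.

\begin{lemma}\label{curves}
There is a constant $c$ such that the following hold for all $\gamma$.
\begin{enumerate}
\item[(a)] The rank of $U_\gamma(L)$ is at most $c$, and its Harder--Narasimhan slopes are within $c\,d(\gamma)$ of $\mu_\gamma(L)$. The torsion of $\cH(\gamma^*V_L)$ has length at most $c\,d(\gamma)$.
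\item[(b)] $|\mu_\gamma(LL')-\mu_\gamma(L)-\mu_\gamma(L')|\le c\,d(\gamma)$.
\end{enumerate}
Moreover, for each $L$ there is $c_L$ with $|\mu_\gamma(L)|\le c_L\,d(\gamma)$ for all $\gamma$.
\end{lemma}

\begin{proof}
Write $d=d(\gamma)$. In a fixed range of degrees, the terms of a standard model are sums of boundedly many $\cO(t)$ with $|t|\le t_0$. After pullback to $C$, their subsheaves have slope at most $t_0d$, and their torsion free quotients have slope at least $-t_0d$. So the images and kernels of the differentials, and the saturations of the images, have degree $O(d)$. It follows that $\cH^q(\gamma^*\widetilde E)$, for $0\le q\le3$, has torsion of length $O(d)$, and that all slopes of its torsion free quotient are $O(d)$. The same argument applied to the single complex $V_L$ proves the last assertion.

Over a discrete valuation ring, a $\mathbb Z/2$-graded complex of finite free modules is a sum of free modules with zero differential and cones of nonzero scalars. Hence the K\"unneth map is bijective modulo torsion. The same decomposition bounds the rank and torsion length of each factor of a triple product by those of the product, since all three factors have positive rank.

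Put $U_t=U_\gamma(L_t)$, where $L_1L_2L_3=\unit$. Tensoring subbundles, and then quotient bundles, gives
\[
\sum_t\mu_{\max}(U_t)\le O(d),\qquad\sum_t\mu_{\min}(U_t)\ge-O(d).
\]
This proves (a), and shows that $\sum_t\mu_\gamma(L_t)=O(d)$. Apply this to the triples $(\unit,\unit,\unit)$, $(LL',(LL')^{-1},\unit)$ and $(L,L',(LL')^{-1})$ to obtain (b).
\end{proof}

\begin{corollary}\label{rr}
Fix $\gamma:C\to X$, and let $(L,\mathcal M)$ range over a set of pairs with $\mathcal M$ a line bundle on $C$. Then $|\mu_\gamma(L)+\deg\mathcal M|$ is bounded if and only if $h^q(\gamma^*V_L\otimes\mathcal M)$ is bounded for each $q$.
\end{corollary}

\begin{proof}
The hypercohomology spectral sequence degenerates on a curve. Sheaves with bounded rank, torsion and slopes have bounded cohomology, which gives one direction. Conversely, bounds for $q=0,1,2$ bound $|\chi(\cH(\gamma^*V_L)\otimes\mathcal M)|$. Now apply Riemann--Roch and Lemma \ref{curves}(a).
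\end{proof}

\subsection{The generic structure of $V_L$}

\begin{lemma}\label{local}
For each $s$ there is an integer $a$ with the following property. Let $V,V',E$ be $\mathbb Z/2$-graded complexes of free modules of rank at most $s$ over a commutative $k$-algebra $\Lambda$, with $V\otimes V'$ homotopy equivalent to $E$. Let $r_0,r_1$ be integers with $2(r_0+r_1)<\rk E$. Suppose that, for $q=0,1$, all minors of size $r_q+1$ of the differential $d^q$ of $E$ vanish. Let $h\in\Lambda$ be divisible by a minor of $d^0$ of size $r_0$ and by a minor of $d^1$ of size $r_1$. Then $h^a\,\id_V$ lies in the image of
\[
H(V)\otimes H(V^\vee)\longrightarrow H(\End V).
\]
\end{lemma}

\begin{proof}
There are finitely many choices of ranks and of positions of the two minors. For each choice, the data, including the homotopy equivalence, are given by finitely many elements subject to polynomial equations. The conclusion is preserved by base change. So it suffices to find $a$ for one universal algebra $\Lambda$.

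Localize at a prime not containing $h$. The differentials of $E$ then have constant rank, so $E$ is equivalent to a nonzero free module with zero differential. Replace $V$ and $V'$ by minimal complexes. Their tensor product is minimal, so it is nonzero and has zero differential. The operators $d_V\otimes1$ and $1\otimes d_{V'}$ change the parity of different factors, so both vanish. Hence $d_V=0$, and the displayed map is bijective at this prime. Its cokernel therefore vanishes after inverting $h$.
\end{proof}

Let $f:Y\to X$ be a morphism from a smooth connected projective variety. Let $U_Y(L)$ be the reflexive hull of $\cH(f^*V_L)$.

\begin{lemma}\label{generic}
There is a constant $m$ such that, for all $f$ and $L$, some form $h$ of degree $m$ with $f^*h\ne0$ has the following properties, where $U=U_Y(L)$.
\begin{enumerate}
\item[(a)] Multiplication by $h^2$ on $\cH(f^*V_L)$ factors through $U$.
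\item[(b)] For every curve $\gamma:C\to Y$ with $\gamma^*f^*h\ne0$,
\[
\Bigl|\mu_{f\gamma}(L)-\frac{c_1(U)\cdot\gamma}{\rk U}\Bigr|\le m\,d(f\gamma).
\]
\end{enumerate}
Furthermore, suppose that $f$ ranges over a smooth projective family with a base of finite type, and $L$ ranges over $\Gamma$. Then the sheaves $\cEnd(U_Y(L))$ form a bounded family.
\end{lemma}

\begin{proof}
Put $V=f^*V_L$ and $V'=f^*(V_{L^{-1}}\otimes V_\unit)$. Let $E$ be the pullback of a standard model for $V\otimes V'$. For each differential of $E$, choose a nonzero minor of maximal size. It comes from a form of bounded degree.

At every point, the local minimal models of $V$ and $V'$ have rank at most $\rk E$, because their fibres are not acyclic. Apply Lemma \ref{local} to the product of the two minors. After raising it to a fixed power and multiplying by a power of a coordinate, we obtain a form $h$ of a fixed degree $m$ such that locally
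\begin{equation}\label{split}
h\,\id_V=\sum_tv_t\otimes v_t^*,\qquad v_t\in\cH(V),\quad v_t^*\in\cH(V^\vee).
\end{equation}

By \eqref{split}, $h$ kills the kernel and the cokernel of $\cH(V)\to U$. Send $u\in U$ to $h$ times a lift of $hu$. This is well defined, and it proves (a).

For (b), let $r=\rk U$, and let $I$ be the torsion free quotient of $\gamma^*\bigwedge^r\cH(V)$. It embeds in the line bundles $\gamma^*\det U$ and $\det U_{f\gamma}(L)$. The $v_t^*$ define functionals on $U$ and on $U_{f\gamma}(L)$. So the $r$th exterior power of \eqref{split} shows that $h^r$ kills both cokernels. Thus the degree of each line bundle exceeds $\deg I$ by a number between $0$ and $rm\,d(f\gamma)$. This proves (b).

For the last assertion, choose $e\in\{0,1\}$ such that the reflexive hull $U'$ of $\cH^e(V')$ is nonzero. By the K\"unneth formula in codimension one, the reflexive hull of $U\otimes U'$ is a direct summand of the reflexive hull $\mathcal F$ of $\cH^e(E)\oplus\cH^{e+1}(E)$. The sheaves $\mathcal F$ form a bounded family. The map $\varphi\mapsto\varphi\otimes1$ identifies $\cEnd(U)$ with a saturated subsheaf of $\cEnd(\mathcal F)$ of degree zero. Such subsheaves form a bounded family, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}.
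\end{proof}

\subsection{Bounded slopes give a finite set}
We use the following form of \cite[Theorem 4.4]{La}, due to Maruyama in characteristic zero. Consider reflexive sheaves $U$ on the fibres of a smooth projective family of relative dimension $j$, with a very ample class $H$. Suppose that their ranks and degrees are bounded, and that $\mu_{\max}(U)$ is bounded above. If $j\ge2$, suppose also that $\chi(U|_S)$ is bounded below, where $S$ is the intersection of $j-2$ general members of $|H|$. Then the sheaves $U$ form a bounded family.

\begin{theorem}\label{bounded}
For every $K\ge0$, the set
\[
\Gamma_K=\{L\in\Gamma:|\mu_\gamma(L)|\le K\,d(\gamma)\text{ for all curves }\gamma\text{ in }X\}
\]
is finite.
\end{theorem}

\begin{proof}
Call a family of coherent sheaves $\mathcal W$ on $\PP$ \emph{controlled} if, for each $i$, the numbers $h^i(V_L\otimes\mathcal W)$ are bounded as $L$ ranges over $\Gamma_K$ and $\mathcal W$ over the family. This property passes to direct summands and to a fixed twist. It satisfies two out of three in short exact sequences.

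We prove that every bounded family is controlled, by induction on the maximal dimension $j$ of the supports. Taking $\mathcal W=\cO_\PP$ and applying (V3) will give the theorem. The case of empty supports is trivial.

\emph{Step 1: reduction to integral subschemes of $X$.}
By noetherian induction, we may assume that the base of the family is integral, and we may replace it by a dense open subset of a finite cover. Thus constructions over its geometric generic point can be spread out. The geometric generic fibre has a finite filtration by twists of structure sheaves of integral subschemes. So we may assume that $\mathcal W=\cO_Z$, with $Z$ integral of dimension $j$.

If $Z\not\subseteq X$, one of the forms $g$ in (V1) is nonzero on $Z$. It acts by zero on the hypercohomology of $V_L\otimes\cO_Z$. This hypercohomology therefore embeds in that of $V_L\otimes\cO_Z/(g)$, and induction applies. We may thus assume that $Z\subseteq X$.

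\emph{Step 2: reduction to a smooth family.}
By de Jong's theorem \cite{dJ}, we may assume that there is a smooth projective family of alterations $f:Y\to Z$. The higher direct images of $\cO_Y$ have supports of dimension less than $j$. So does the cokernel of a suitable injection $\cO_Z(t)^{\oplus e}\to f_*\cO_Y$. It therefore suffices to bound $h^i(f^*V_L)$ for each $i$. Fix a relatively very ample class $H$ with $H-f^*\cO(1)$ ample.

\emph{Step 3: the sheaves $U=U_Y(L)$ form a bounded family.}
Their ranks $r$ are bounded. Let $h$ be as in Lemma \ref{generic}. Since $L\in\Gamma_K$, there is a constant $K_1$ such that
\begin{equation}\label{c1}
|c_1(U)\cdot C|\le K_1\,H\cdot C
\end{equation}
for every integral curve $C\subseteq Y$ on which $h$ is nonzero. So the degrees of the sheaves $U$ are bounded. Also $\mu_{\max}(U)-\mu_{\min}(U)\le\mu_{\max}(\cEnd U)$ is bounded. This suffices when $j\le1$.

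For $j\ge2$, let $S$ be a general complete intersection surface, and put $\delta=c_1(U)|_S$. By Riemann--Roch,
\[
\chi(U|_S)=\frac r2\,\chi(\cO_S)+\frac{\chi(\cEnd U|_S)}{2r}+\frac{\delta^2}{2r}-\frac{\delta\cdot K_S}{2}.
\]
The first two terms are bounded. Choose a constant $e'$ such that $e'H\pm K_S$ are ample. Inequality \eqref{c1} holds for all ample classes on $S$, because their multiples move. Hence $\delta\cdot K_S$ is bounded, and $\beta=K_1H+\delta$ is pseudoeffective of bounded degree.

By adjunction, every integral curve $C\subseteq S$ satisfies
\[
C^2\ge-2-K_S\cdot C\ge-(2+e')(H\cdot C)^2.
\]
Distinct curves intersect nonnegatively. So the same lower bound holds for effective real divisors, and by continuity for $\beta$. Thus $\delta^2$ is bounded below. So is $\chi(U|_S)$, and Langer's theorem applies.

\emph{Step 4: the inductive step.}
By Step 3 and Lemma \ref{generic}(a), multiplication by $h^2$ has bounded rank on $H^q(Y,\cH^a(f^*V_L))$, for each $q$ and $a$. The hypercohomology of $f^*V_L$ in a given degree has a filtration with $j+1$ subquotients, each a subquotient of such a group.

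Multiplication by $h^2$ therefore moves a subspace of bounded codimension in each filtration step into the next step. So $h^{2(j+1)}$ has bounded rank as a map into $H^i(Y,f^*V_L)$. Its cokernel embeds in
\[
H^i(Y,f^*V_L\otimes\cO_D),
\]
where $D$ is the divisor of $f^*h^{2(j+1)}$. The sheaves $R^qf_*\cO_D$ form a bounded family with supports of dimension less than $j$. They are controlled by induction, so $h^i(f^*V_L)$ is bounded.
\end{proof}

\section{The degree homomorphism}

\subsection{Definition of the degree}
By Lemma \ref{curves}(b), all commutators in $\Gamma$ lie in a single set $\Gamma_K$. So there are finitely many of them. It follows that $[\Gamma,\Gamma]$ is finite. Indeed, all commutators already occur in a finitely generated subgroup. Each generator of that subgroup has finitely many conjugates, so its centre has finite index, and Schur's theorem applies.

By Lemma \ref{curves}(b), the limit
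\[
\deg_\gamma(L)=\lim_{t\to\infty}\mu_\gamma(L^t)/t
\]
exists, and
\begin{equation}\label{close}
|\deg_\gamma(L)-\mu_\gamma(L)|\le c\,d(\gamma).
\end{equation}
The elements $(LL')^t$ and $L^tL'^t$ differ by an element of the finite group $[\Gamma,\Gamma]$. So $\deg_\gamma:\Gamma\to\mathbb R$ is a homomorphism.

Let $Y\to X$ be a morphism from a projective variety. For an integral curve $C\subseteq Y$, define $\deg_C$ and $\mu_C$ using its normalization. Extend $\deg$ linearly to one-cycles. It is compatible with proper pushforward.

\begin{lemma}\label{rational}
For each $L$, the degree of $L$ vanishes on one-cycles that are rationally equivalent to zero.
\end{lemma}

\begin{proof}
By resolution of surfaces and Stein factorization, it suffices to consider a smooth projective surface $S\to X$ with a fibration $\pi:S\to B$ over a smooth curve, where $\pi_*\cO_S=\cO_B$. We must show that all closed fibres have the same degree. The geometric generic fibre $F$ is integral \cite[Corollary 7.3]{Bad}. We compare it with a fixed closed fibre $F_0=\sum m_iC_i$.

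The classes of the $C_i$ are numerically independent, by Zariski's lemma. So for each $L$ there is a line bundle $\mathcal M$ on $S$ such that
\[
|\mathcal M\cdot C_i+\mu_{C_i}(L)|
\]
is bounded for all $i$, independently of $L$.

The sheaf $\cO_{F_0}$ has a finite filtration by line bundles on the $C_i$. Each of these differs by a sheaf of finite length from the direct image of a line bundle on the normalization. The fibres of $V_L$ have cohomology of bounded dimension. So Corollary \ref{rr} shows that $h^q(F_0,V_L\otimes\mathcal M)$ is bounded for each $q$.

By semicontinuity the same holds on $F$, and hence on its normalization. Corollary \ref{rr} now shows that $\mu_F(L)+\mathcal M\cdot F$ is bounded. Since $\mathcal M\cdot F=\sum m_i\,\mathcal M\cdot C_i$, the difference
\[
\mu_F(L)-\sum m_i\,\mu_{C_i}(L)
\]
is bounded. Replace $L$ by $L^t$, divide by $t$, and let $t\to\infty$.
\end{proof}

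\subsection{The degree is numerical}
Let $N^1(Y)_{\mathbb R}$ be the space of real divisor classes modulo numerical equivalence. It is finite dimensional by the theorem of the base \cite{Kl}.

\begin{proposition}\label{class}
Let $f:Y\to X$ be a morphism from a smooth projective scheme. There is a homomorphism $\delta:\Gamma\to N^1(Y)_{\mathbb R}$ such that $\deg_C(L)=\delta(L)\cdot C$ for every integral curve $C\subseteq Y$.
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected of dimension $j\ge2$. Fix $L$ and $C$. Choose a very ample class $H$ such that $\mathcal I_C(H)$ is globally generated. For $t\ge1$, put $U_t=U_Y(L^t)$, and let $h_t$ be the form given by Lemma \ref{generic} for $L^t$.

Intersecting $j-1$ general members of $|\mathcal I_C(H)|$ gives a cycle $eC+C'$, where $e\ge1$ and no component of $C'$ lies in $\{h_t=0\}$. This cycle is rationally equivalent to a general complete intersection curve $C''$, which does not lie in $\{h_t=0\}$. The degrees of $C'$ and $C''$ are bounded independently of $t$.

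Apply Lemma \ref{generic}(b) and \eqref{close} to the components of $C'$ and $C''$. Together with Lemma \ref{rational}, they show that
\[
\deg_C(L^t)-\frac{c_1(U_t)\cdot C}{\rk U_t}
\]
is bounded as $t$ varies. Hence the intersection numbers of $c_1(U_t)/(t\rk U_t)$ with $C$ converge to $\deg_C(L)$. This holds for every $C$. So these classes converge in $N^1(Y)_{\mathbb R}$, and their limit is the required class $\delta(L)$. It is additive in $L$ because each $\deg_C$ is.
\end{proof}

\subsection{Proof of Theorem B}
By Proposition \ref{axioms}, the results above apply to $\Gamma=\Pic_c(\sT)$. Let $f:Y\to X$ be a surjection from a smooth projective scheme. One exists by \cite{dJ}. Let $\mathcal N\subseteq N^1(Y)_{\mathbb R}$ be the span of $\delta(\Gamma)$. For $x\in\mathcal N$, put
\[
\|x\|=\sup\frac{|x\cdot C|}{f^*\cO(1)\cdot C},
\]
where $C$ runs over the integral curves not contracted by $f$. If there are no such curves, put $\|x\|=0$. By \eqref{close} and the last assertion of Lemma \ref{curves}, the supremum is finite on $\delta(\Gamma)$. So it is a seminorm on the finite dimensional space $\mathcal N$, and it is bounded on bounded sets.

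Every nonconstant curve in $X$ defined over $k$ lifts to $Y$ after a finite cover. Consequently
\[
|\mu_\gamma(L)|\le\bigl(\|\delta(L)\|+c\bigr)\,d(\gamma)
\]
for all curves $\gamma$ over $k$. Only such curves enter the proof of Theorem \ref{bounded}. That theorem therefore shows that the preimage under $\delta$ of every bounded set is finite.

So $\delta$ has finite kernel and discrete image. The image is free abelian of rank at most $\dim N^1(Y)_{\mathbb R}$, and the kernel is the torsion subgroup. This proves (a) and (c). Finally, $\delta(L)=0$ if and only if all degrees of $L$ vanish, which proves (b). \qed

\section{Examples to Theorem B}

The categories in Corollary D are braided, so $\Pic_c(\sT)=\Pic(\sT)$. In each case it remains to verify (cl) for $\bT^{\boxtimes3}$.

\subsection{Drinfeld doubles}
Let $\mathbb G$ be a smooth algebraic group with a \emph{quasi-logarithm}. This is a conjugation equivariant morphism $\mathbb G\to\operatorname{Lie}\mathbb G$ that sends the identity to zero and whose differential there is the identity. General linear groups, and semisimple groups in very good characteristic, have one.

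Let $\bT$ be the module category of the Drinfeld double of a Frobenius kernel $\mathbb G_r$. Negron \cite{Ne} shows that the thick ideals of $\sT$ are classified by cohomological support, with (fg) supplied by \cite{FN}. The category $\bT^{\boxtimes3}$ is obtained in the same way from $\mathbb G^3$, which also has a quasi-logarithm. This proves Corollary D(a).

\subsection{Unipotent supergroup schemes}
Let $\bT$ be the category of finite dimensional representations of a unipotent finite supergroup scheme $\Omega$, with even morphisms. Let $\bT'$ be the corresponding category for $\Omega^3$. It satisfies (fg) by \cite{Dr}, and its thick ideals are classified by cohomological support \cite{BIKP2}.

The category $\bT^{\boxtimes3}$ is an equivariantization of $\bT'$ by a group of order four, which is invertible in $k$. So it satisfies (fg), each object $M$ is a summand of $\operatorname{Ind}\operatorname{Res}M$, and $W(\operatorname{Res}M)$ is the preimage of $W(M)$. If $W(M)\subseteq W(N)$, then $\operatorname{Res}M\in\langle\operatorname{Res}N\rangle$. Induction and the projection formula give $M\in\langle N\rangle$. This proves Corollary D(b).

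\subsection{Finite group schemes}
Let $\bT$ be the representation category of a finite group scheme $\Omega$. Then $\bT^{\boxtimes3}$ is that of $\Omega^3$. It satisfies (fg) by Friedlander and Suslin \cite{FS}, and (cl) by the classification of thick tensor ideals in \cite{FP,BIKP1}. This proves Corollary D(c), which is the statement conjectured in \cite{CN1}.

\end{document}
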